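\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dorb}{d^{\operatorname{orb}}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title{A spectral gap approach to the Peterson--Thom conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hayes showed that strong convergence of tensor products of GUE matrices
implies that every nonamenable subalgebra of a free group factor has positive
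$1$-bounded entropy in the presence of that factor, and hence implies the
Peterson--Thom conjecture. We give a short proof of both conclusions that
does not use the hypothesis. It combines Popa's free deformation with a
counting argument. The only inputs from random matrix theory are asymptotic
freeness and concentration of measure on the unitary group.
\end{abstract}

\maketitle

\section{Introduction}

By Connes' theorem \cite{Connes}, a tracial von Neumann algebra is amenable
exactly when it is hyperfinite. One way to study a nonamenable algebra is
therefore to ask how its amenable subalgebras fit together. For the free group
factor $L(\F_r)$ this began with Popa's proof that each generator spans a
maximal amenable subalgebra \cite{Popa83}. Peterson and Thom \cite{PT}
conjectured that a diffuse amenable subalgebra of $L(\F_r)$ has only one
maximal amenable extension. This was first checked in particular cases, such as
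subalgebras of the generator and radial masas \cite{Houdayer,Wen}.

The conjecture was settled in two stages. First, Hayes \cite{Hayes22} reduced it
to a question about random matrices, by way of the $1$-bounded entropy
$h(Q:M)$ of an inclusion $Q\leq M$. Let $X^{(k)},Y^{(k)}$ be independent
$r$-tuples of independent $k\times k$ GUE matrices, and let $s$ be a standard free
semicircular $r$-tuple. The question was whether
\begin{equation}\label{E:strong}
\|P(X^{(k)}\otimes 1,1\otimes Y^{(k)})\|_\infty\longrightarrow
\|P(s\otimes 1,1\otimes s)\|_{\min}
\quad\text{in probability, for every polynomial $P$.}
\end{equation}
Second, this strong convergence, or its version for Haar unitaries, was proved by
Belinschi--Capitaine \cite{BeCa} and Bordenave--Collins \cite{BoCo}, and then in
\cite{MdlS,Parraud,CGvH}. Recently Hayes, Jekel and Kunnawalkam Elayavalli
\cite{HJK26} gave a more economical reduction, to a different norm estimate
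which they pose as a conjecture. Every proof we know of passes through an
operator norm estimate for tensor products of random matrices.

The main theorem of \cite{Hayes22}, Theorem 1.1 there, says that
\eqref{E:strong} implies statement (ii) below and that (ii) implies (i). We
prove it in the stronger form in which the hypothesis is deleted.

\begin{thm}\label{T:main}
Let $r\geq 2$ be an integer.
\begin{enumerate}[(i)]
\item Every diffuse amenable $Q\leq L(\F_r)$ is contained in a unique maximal
amenable subalgebra of $L(\F_r)$.
\item Every nonamenable $Q\leq L(\F_r)$ satisfies $h(Q:L(\F_r))>0$.
\end{enumerate}
\end{thm}

The proof is thus a replacement for both stages. It does not use strong
convergence, exactness, local reflexivity, or noncommutative functional calculus.

Here is the idea. To prove (ii) we must find $e^{ck^2}$ matrix models for $Q$ that
stay far apart under unitary conjugation. Hayes compares two independent models.
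We compare small random perturbations of a single model. Nonamenability gives
$u_1,\dots,u_m\in Q$ such that $\frac1m\sum_j u_j\otimes\overline{u_j}$ has small
norm. Let $A_1,\dots,A_m$ be matrices modelling them, and take the perturbation so
small that it barely moves the $A_j$. A unitary that conjugates one perturbed model
to another then almost commutes with the $A_j$. So it is essentially determined by
a vector in the space where $\frac1m\sum_j A_j\otimes\overline{A_j}$ has large
singular values. We make no attempt to show that this space is zero. Convergence of
moments shows that its dimension is an arbitrarily small fraction of $k^2$, so there
are very few conjugating unitaries. On the other hand, however small the
perturbation is, it moves some other element $u_0\in Q$ by a definite amount. By
concentration of measure, the model for $u_0$ then takes exponentially many
separated values, too many for those unitaries to account for.

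The ingredients have known sources. Attacking the conjecture through (ii), with
Haagerup's criterion for amenability, is Hayes' idea \cite{Hayes22}. Playing
concentration against $1$-bounded entropy goes back to Hayes, Jekel, Nelson and
Sinclair \cite{HJNS}. The deformation is a variant of Popa's, and the device of
choosing it so small that it almost fixes a set with spectral gap comes from his
proof of solidity \cite{Popa07}. Volume bounds for approximate commutants are
standard in free entropy theory \cite{Voi96,Jung}. What we have not found elsewhere
is the use of Popa's argument on microstates, with a dimension count in place of a
norm bound.

Hayes deduces his main theorem from a criterion for general ensembles
\cite[Theorem 1.2]{Hayes22}. We do not need that criterion. Since it concerns
algebras other than $L(\F_r)$, we include a short proof of it for completeness. That
proof follows Hayes' strategy, and its terms are defined in Section \ref{S:general}.

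\begin{thm}[Hayes]\label{T:general}
Let $M$ be a tracial von Neumann algebra generated by $x=(x_1,\dots,x_l)$. Let
$X^{(k)}$ be random $l$-tuples of $n(k)\times n(k)$ matrices, with $n(k)\to\infty$.
Assume that for some $R\in[0,\infty)^l$ they are $R$-bounded with probability
tending to $1$, that their laws converge in probability to that of $x$, and that
they have exponential concentration at scale $n(k)^2$.
\begin{enumerate}[(i)]
\item Let $f$ be a finite tuple of noncommutative functions with
$h(W^*(f(x)):M)\leq0$. Then there are deterministic tuples $A^{(k)}$ converging in
law to $x$ such that $\dorb(f(X^{(k)}),f(A^{(k)}))\to0$ in probability.
\item Let $Y^{(k)}$ be an independent copy of $X^{(k)}$. Suppose that $C^*(x)$ is
locally reflexive and that $(X^{(k)}\otimes1,1\otimes (Y^{(k)})^t)$ converges
strongly in probability to $(x\otimes1,1\otimes x^{op})$. Then every $Q\leq M$ with
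$h(Q:M)\leq0$ is amenable, and every diffuse amenable subalgebra of $M$ has a unique
maximal amenable extension.
\end{enumerate}
\end{thm}

Section \ref{S:background} states the classical results we quote and sets up the
deformation. Section \ref{S:count} contains the counting lemma, and Section
\ref{S:proof} proves Theorem \ref{T:main}. Section \ref{S:general}, which is
independent of those two, proves Theorem \ref{T:general}. Section \ref{S:close}
has some final comments.

\section{Background}\label{S:background}

\subsection{General conventions and notation}

All von Neumann algebras carry a faithful normal tracial state $\tau$, and
$Q\leq M$ denotes a unital von Neumann subalgebra. On $M_k(\C)$ the trace is the
normalized trace $\tr$, and $\cU(k)$ is the unitary group. We write
$\|\cdot\|_\infty$ for the operator norm and $\|z\|_2=\tau(z^*z)^{1/2}$. For a
finite tuple, $\|z\|_2^2=\sum_j\|z_j\|_2^2$. A \emph{contraction} is an element with
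$\|z\|_\infty\leq1$. We put $\overline z=(z^*)^{op}\in M^{op}$, which for matrices is
the entrywise conjugate. We identify $M_k(\C)\otimes M_k(\C)$ with the operators on
the $k^2$-dimensional Hilbert space $(M_k(\C),\|\cdot\|_2)$, letting
$A\otimes\overline B$ act by $C\mapsto ACB^*$.

Let $a=(a_1,\dots,a_r)$ be the generators of $\F_r$, viewed as unitaries in
$L(\F_r)$. A \emph{contractive polynomial} is an $f\in\C[\F_r]$ of norm at most $1$ in
the full group $C^*$-algebra. Then $f(U)$ is a contraction for every $r$-tuple $U$ of
unitaries, and $U\mapsto f(U)$ is $\|\cdot\|_2$-Lipschitz with a constant depending
only on $f$. By Kaplansky's density theorem, every contraction in $L(\F_r)$ is a
$\|\cdot\|_2$-limit of elements $f(a)$ with $f$ a contractive polynomial.

Nonamenability enters through Haagerup's criterion.

\begin{thm}[{\cite[Lemma 2.2]{Haagerup}}]\label{T:Haagerup}
If $Q$ is nonamenable, there is a nonzero central projection $p\in Q$ with the
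following property. For every $\delta>0$ there are unitaries $u_1,\dots,u_m$ of $Qp$
with
\[\Big\|\frac1m\sum_{j=1}^m u_j\otimes\overline{u_j}\Big\|_\infty<\delta.\]
\end{thm}

Haagerup states this for $\delta=1$. Powers of such an average are averages of the
same form, which gives every $\delta$. Note that $Qp$ is diffuse: otherwise it would
have a matrix algebra as a direct summand, and there the average fixes the identity
matrix.

\subsection{Laws, microstates, and $1$-bounded entropy}

The \emph{law} $\ell_z$ of a tuple $z$ is the functional $P\mapsto\tau(P(z))$ on
$*$-polynomials. Laws carry the topology of pointwise convergence. On tuples with a
fixed operator norm bound, $z\mapsto\ell_z$ is $\|\cdot\|_2$-continuous. For finite
tuples of $k\times k$ matrices, set
\[\dorb(B,B')=\min_{W\in\cU(k)}\|B-WB'W^*\|_2.\]

\begin{defn}
Let $x$ be a finite tuple generating $M$, and let $y$ be a finite tuple in $M$. Fix an
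operator norm bound for each entry of $(y,x)$. For a neighborhood $\cO$ of
$\ell_{y,x}$, let $\Gamma^{(k)}(y:\cO)$ be the set of tuples $B$ in $M_k(\C)$ for which
there is a tuple $A$ such that $(B,A)$ obeys these bounds and $\ell_{B,A}\in\cO$. Let
$K_\varepsilon$ denote the covering number by open $\dorb$-balls of radius
$\varepsilon$. Put
\[h(y:x)=\sup_{\varepsilon>0}\,\inf_{\cO}\,\limsup_{k\to\infty}
\frac1{k^2}\log K_\varepsilon\big(\Gamma^{(k)}(y:\cO)\big).\]
For $Q\leq M$, the \emph{$1$-bounded entropy} $h(Q:M)$ is the supremum of $h(y:x)$
over finite tuples $y$ in $Q$.
\end{defn}

This invariant is due to Jung \cite{Jung} and Hayes \cite{Hayes18}. It does not depend
on $x$ or on the norm bounds, and it may equally be computed from one generating
tuple of $Q$, as in \cite{Hayes22}. See \cite[Appendix A]{Hayes18} and
\cite[Section 2.2 and Appendix]{HJK25}. To pass from (ii) to (i) in Theorem
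\ref{T:main} we use two basic properties from the same sources.
\begin{enumerate}[\bf P1:]
\item If $Q\leq M$ is amenable, then $h(Q:M)\leq0$.
\item If $Q_1,Q_2\leq M$ and $Q_1\cap Q_2$ is diffuse, then
$h(Q_1\vee Q_2:M)\leq h(Q_1:M)+h(Q_2:M)$ \cite[Lemma A.12]{Hayes18}.
\end{enumerate}

\subsection{Haar unitaries and concentration}

We give $\cU(k)^r$ its Haar probability measure and the metric $\|\cdot\|_2$.

\begin{thm}[Voiculescu \cite{Voi91}]\label{T:free}
As $k\to\infty$, the law of a fixed number of independent Haar unitaries in $\cU(k)$
converges in probability to the law of the generators of a free group.
\end{thm}

\begin{thm}[{\cite[Corollary 17]{MM}}]\label{T:conc}
There is an absolute constant $\kappa>0$ such that every $L$-Lipschitz function
$\Phi\colon\cU(k)^r\to\R$ satisfies
$\P(\Phi\leq\E\Phi-s)\leq\exp(-\kappa k^2s^2/L^2)$ for all $s>0$.
\end{thm}

\subsection{The free deformation}

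Fix $0<t<1/2$. For $r$-tuples $U,V$ of unitaries in one tracial von Neumann algebra,
define an $r$-tuple of unitaries by
\[U_V=\big(e^{t(V_i-V_i^*)}U_i\big)_{i=1}^r.\]
The exponential is $1$-Lipschitz for $\|\cdot\|_2$ on skew-adjoint elements, so
$V\mapsto U_V$ is $1$-Lipschitz. View $L(\F_r)$ inside $L(\F_{3r})$, where $\F_{3r}$ is
freely generated by the three $r$-tuples $a,b,b'$. The next lemma is the standard
computation for Popa's deformation \cite{Popa07}.

\begin{lem}\label{L:deform}
There are trace-preserving embeddings $\alpha_t,\alpha_t'\colon L(\F_r)\to L(\F_{3r})$
with $\alpha_t(a)=a_b$ and $\alpha_t'(a)=a_{b'}$. They have these properties.
\begin{enumerate}[(i)]
\item For each $z\in L(\F_r)$, we have $\|\alpha_t(z)-z\|_2\to0$ as $t\to0$.
\item Fix $t$. If $(z_n)$ is a bounded sequence tending weakly to $0$ with
$\|z_n\|_2=\theta$, then $\|\alpha_t(z_n)-\alpha_t'(z_n)\|_2\to\sqrt2\,\theta$.
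\end{enumerate}
\end{lem}

\begin{proof}
For each edge $e=(\gamma,\gamma a_i)$ of the Cayley tree of $\F_r$, put
$b_e=\gamma b_i\gamma^{-1}$ and $b_e'=\gamma b_i'\gamma^{-1}$. These elements freely
generate the kernel $K$ of the map $\F_{3r}\to\F_r$ that kills $b$ and $b'$. So the
unitaries $w_e=e^{t(b_e-b_e^*)}$ and $w_e'=e^{t(b_e'-b_e'^*)}$ of $L(K)$ are freely
independent. They and their inverses have trace
\[\rho=\frac1{2\pi}\int_0^{2\pi}\cos(2t\sin s)\,ds\in(0,1).\]
For $\gamma\in\F_r$, let $\alpha_t(\gamma)$ be the word $\gamma$ evaluated at $a_b$.
Moving the letters $a_i^{\pm1}$ to the right gives
\[\alpha_t(\gamma)=w_{e_1}^{\pm1}\cdots w_{e_{|\gamma|}}^{\pm1}\,\gamma,\]
where $e_1,\dots,e_{|\gamma|}$ are the distinct edges on the geodesic from $1$ to
$\gamma$. The same holds for $\alpha_t'$ with $w'$ in place of $w$. Thus $\gamma$,
$\alpha_t(\gamma)$ and $\alpha_t'(\gamma)$ lie in $\ell^2(K\gamma)$, and these spaces are
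orthogonal for different $\gamma$. In particular $\alpha_t,\alpha_t'$ preserve the
trace, so they extend to $L(\F_r)$. By freeness,
$\ip{\alpha_t(\gamma),\gamma}=\rho^{|\gamma|}$ and
$\ip{\alpha_t(\gamma),\alpha_t'(\gamma)}=\rho^{2|\gamma|}$. For
$z=\sum_\gamma z_\gamma\gamma$ we get
\[\|\alpha_t(z)-z\|_2^2=2\sum_\gamma(1-\rho^{|\gamma|})|z_\gamma|^2,\qquad
\|\alpha_t(z)-\alpha_t'(z)\|_2^2=2\sum_\gamma(1-\rho^{2|\gamma|})|z_\gamma|^2.\]
Now (i) holds because $\rho\to1$ as $t\to0$, and (ii) holds because
$\gamma\mapsto\rho^{2|\gamma|}$ vanishes at infinity.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Counting almost commuting unitaries}\label{S:count}

For contractions $A_1,\dots,A_m\in M_k(\C)$, write
\[T_A=\frac1m\sum_{j=1}^m A_j\otimes\overline{A_j},\qquad
P_A=\frac1m\sum_{j=1}^mA_jA_j^*.\]
The positive contraction $P_A$ will model the projection $p$ of Theorem
\ref{T:Haagerup}. When the $A_j$ are unitary, $P_A=1$.

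\begin{lem}\label{L:count}
Let $0<\delta<1$ and $n\geq1$, and suppose that
$(\tr\otimes\tr)((T_A^*T_A)^n)\leq\delta^{2n}$. Then there is a set
$\cS\subseteq M_k(\C)$ of contractions, with $|\cS|\leq(3/\delta)^{2k^2/4^n}$, such that
for every $W\in\cU(k)$,
\[\max_j\|A_j-WA_jW^*\|_2\leq3\delta\quad\Longrightarrow\quad
\min_{S\in\cS}\|WP_A-S\|_2\leq9\delta.\]
\end{lem}

\begin{proof}
By Markov's inequality, at most $k^2/4^n$ of the $k^2$ singular values of $T_A$ exceed
$2\delta$. Let $E$ be the span of the corresponding left singular vectors. For
$W\in\cU(k)$, the matrix $T_A(W)=\frac1m\sum_jA_jWA_j^*$ is a contraction, and it lies
within $2\delta$ of the $\|\cdot\|_2$-unit ball of $E$. By comparison of volumes, that
ball is covered by at most $(3/\delta)^{2\dim E}$ balls of radius $\delta$. So
$T_A(\cU(k))$ is covered by as many balls of radius $3\delta$. Form $\cS$ by picking a
point of $T_A(\cU(k))$ from each of these balls that contains one. Then every $T_A(W)$
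is within $6\delta$ of $\cS$. Finally, if $W$ satisfies the hypothesis, then
\[\|T_A(W)-WP_A\|_2=\Big\|\frac1m\sum_{j=1}^m(A_jW-WA_j)A_j^*\Big\|_2\leq3\delta.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}\label{S:proof}

Put $M=L(\F_r)$.

\begin{proof}[Proof of (ii)]
Let $Q\leq M$ be nonamenable.

\smallskip
\emph{Step 1: choosing elements of $Q$.}
Take $p$ from Theorem \ref{T:Haagerup} and set $\delta=\|p\|_2/50$. Make the following
choices in order.
\begin{itemize}
\item Choose unitaries $u_1,\dots,u_m$ of $Qp$ with
$\|\frac1m\sum_{j=1}^m u_j\otimes\overline{u_j}\|_\infty<\delta$.
\item By Lemma \ref{L:deform} (i), choose $t$ with $\|\alpha_t(z)-z\|_2<\delta$ for
$z\in\{p,u_1,\dots,u_m\}$. Write $\alpha=\alpha_t$ and $\alpha'=\alpha'_t$.
\item Since $Qp$ is diffuse, it contains a sequence of unitaries tending weakly to $0$.
By Lemma \ref{L:deform} (ii), choose a unitary $u_0$ of $Qp$ with
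$\|\alpha(u_0)-\alpha'(u_0)\|_2>50\delta$.
\item Choose a contractive polynomial $g$ with $\|g(a)-u_0\|_2<\delta$, and let $L>0$ be a
Lipschitz constant for $g$.
\item Put $c=\kappa\delta^2/(2L^2)$, and choose $n$ with $(3/\delta)^{2/4^n}\leq e^c$.
\end{itemize}
Let $u=(u_0,u_1,\dots,u_m)$. We will show that $h(u:a)\geq c$, using the norm bound $1$
for every entry. Fix an open neighborhood $\cO$ of $\ell_{u,a}$. None of the choices
above depends on $\cO$.

\smallskip
\emph{Step 2: random microstates.}
Let $f=(f_0,\dots,f_m)$ be contractive polynomials, to be chosen in a moment. For
$U,V,V'\in\cU(k)^r$, put
\[A=(f_j(U))_{j=1}^m,\qquad B(V)=(f_j(U_V))_{j=0}^m,\qquad Z(V)=g(U_V).\]
Consider these conditions:
\begin{enumerate}[(a)]
\item $\ell_{B(V),U_V}\in\cO$;
\item $\|B_j(V)-A_j\|_2<\delta$ for $1\leq j\leq m$;
\item $\|B_0(V)-Z(V)\|_2<\delta$ and $\|B_0(V)-P_AB_0(V)P_A\|_2<2\delta$;
\item $(\tr\otimes\tr)((T_A^*T_A)^n)<\delta^{2n}$;
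\item $\|Z(V)-Z(V')\|_2>48\delta$.
\end{enumerate}
Each is an open condition on the joint law of $(A,B(V),U_V,Z(V),Z(V'))$. For (d), this
is because the left side is the average of
$|\tr(A_{i_1}^*A_{j_1}\cdots A_{i_n}^*A_{j_n})|^2$ over all indices. By Step 1, all five
conditions hold for the law of
\[\big((u_j)_{j=1}^m,\ \alpha(u),\ \alpha(a),\ \alpha(g(a)),\ \alpha'(g(a))\big).\]
For the second part of (c), note that $P_A$ becomes $p$ here. Since $u_0=pu_0p$, we have
$\|\alpha(u_0)-p\alpha(u_0)p\|_2\leq2\|\alpha(p)-p\|_2<2\delta$.

Choose $f$ with $f(a)$ so close to $u$ in $\|\cdot\|_2$ that the conditions still hold
when $u$ is replaced by $f(a)$. Now let $U,V,V'$ be independent and Haar distributed.
The exponentials in $U_V$ and $U_{V'}$ are uniform limits of polynomials. So by Theorem
\ref{T:free}, the law of $(U,U_V,U_{V'})$ converges in probability to that of
$(a,\alpha(a),\alpha'(a))$. Hence (a)--(e) hold with probability tending to $1$.

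For each large $k$, use Fubini's theorem to fix a value of $U$ for which (a)--(e) hold
with probability at least $23/24$. From now on only $V$ and $V'$ are random. The tuple
$A$ is fixed and satisfies (d). The set $\Omega$ of those $V$ satisfying (a)--(c) has
measure at least $23/24$, and $B(V)\in\Gamma^{(k)}(u:\cO)$ for $V\in\Omega$. By (e),
\[\E\|Z(V)-Z(V')\|_2\geq46\delta.\]
By the triangle inequality, $\E\|Z(V)-C\|_2\geq23\delta$ for every fixed $C\in M_k(\C)$.
The function $V\mapsto\|Z(V)-C\|_2$ is $L$-Lipschitz, so Theorem \ref{T:conc} gives
\begin{equation}\label{E:smallball}
\P\big(\|Z(V)-C\|_2\leq22\delta\big)\leq e^{-2ck^2}\qquad\text{for every }C\in M_k(\C).
\end{equation}

\smallskip
\emph{Step 3: counting orbits.}
Let $\cS$ be the set that Lemma \ref{L:count} provides for $A$. By the choice of $n$, we
have $|\cS|\leq e^{ck^2}$. Fix $V_0\in\Omega$ and put $Y=B_0(V_0)$.

Suppose that $V\in\Omega$ and $\dorb(B(V),B(V_0))<\delta$. Pick $W\in\cU(k)$ with
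$\|B_j(V)-WB_j(V_0)W^*\|_2<\delta$ for $0\leq j\leq m$. Condition (b), for both $V$ and
$V_0$, gives $\|A_j-WA_jW^*\|_2<3\delta$ for $1\leq j\leq m$. So there is an $S\in\cS$ with
$\|WP_A-S\|_2\leq9\delta$. Using (c), and that $Y$, $S$ and $WP_A$ are contractions, we get
\begin{align*}
\|Z(V)-SYS^*\|_2&\leq\|Z(V)-B_0(V)\|_2+\|B_0(V)-WYW^*\|_2\\
&\qquad+\|Y-P_AYP_A\|_2+\|(WP_A)Y(WP_A)^*-SYS^*\|_2\\
&\leq\delta+\delta+2\delta+18\delta=22\delta.
\end{align*}
The matrices $SYS^*$, for $S\in\cS$, do not depend on $V$. By \eqref{E:smallball} and a
union bound,
\[\P\big(V\in\Omega\text{ and }\dorb(B(V),B(V_0))<\delta\big)
\leq|\cS|\,e^{-2ck^2}\leq e^{-ck^2}.\]
This holds for every $V_0\in\Omega$. So for any open $\dorb$-ball of radius $\delta/2$, the
set of $V\in\Omega$ with $B(V)$ in that ball has measure at most $e^{-ck^2}$. Therefore
\[K_{\delta/2}\big(\Gamma^{(k)}(u:\cO)\big)\geq\tfrac{23}{24}\,e^{ck^2}\]
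for all large $k$. Since $\delta$ and $c$ do not depend on $\cO$, we conclude that
$h(Q:M)\geq h(u:a)\geq c>0$.
\end{proof}

\begin{proof}[Proof of (i)]
This is the usual deduction. Amenability passes to closures of increasing unions, so $Q$
has a maximal amenable extension by Zorn's lemma. If $P_1,P_2$ are two such extensions,
then $P_1\cap P_2$ contains $Q$ and so is diffuse. By P1 and P2,
$h(P_1\vee P_2:M)\leq0$. By (ii), $P_1\vee P_2$ is amenable, and maximality gives
$P_1=P_1\vee P_2=P_2$.
\end{proof}

\subsection{Proof of Theorem \ref{T:general}}\label{S:general}

We first define the terms in the statement. We drop the index $k$ and write $X,Y,n$,
where $Y$ is an independent copy of $X$.
\begin{itemize}
\item A tuple $z$ is \emph{$R$-bounded} if $\|z_j\|_\infty\leq R_j$ for all $j$.
\item \emph{Exponential concentration} means that for each $\eta>0$ there is a $c>0$ such
that, for large $k$, the $\dorb$-neighborhood $N_\eta(E)$ of any Borel set $E$ with
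$\P(X\in E)\geq1/2$ satisfies $\P(X\in N_\eta(E))\geq1-e^{-cn^2}$.
\item A \emph{noncommutative function}, in Jekel's sense, is an operator norm bounded
function of $R$-bounded tuples $z$ that is a uniform $\|\cdot\|_2$-limit of finite sums
$\sum_i\phi_i(\ell_z)P_i(z)$. Here the $\phi_i$ are continuous and the $P_i$ are
$*$-polynomials.
\item \emph{Strong convergence} is convergence of the traces and operator norms of all
$*$-polynomials.
\item A $C^*$-algebra $D$ is \emph{locally reflexive} if the inclusion of any
finite-dimensional operator system $E\subseteq D^{**}$ is a pointwise weak$^*$ limit of
completely positive contractions $E\to D$.
\end{itemize}
Both parts of the theorem follow from one observation.

\begin{lem}\label{L:collapse}
Let $y$ be a finite tuple in $M$ with $h(y:x)\leq0$, and let $g$ be a tuple of
$*$-polynomials with $\|g(x)-y\|_2<\varepsilon$. Then
$\P(\dorb(g(X),g(Y))<6\varepsilon)\to1$.
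\end{lem}

\begin{proof}
Polynomials commute with unitary conjugation and are Lipschitz on $R$-bounded tuples. So
there is an $\eta>0$ such that $\dorb(A,A')<2\eta$ implies
$\dorb(g(A),g(A'))<\varepsilon$ for $R$-bounded $A,A'$. Let $c$ be the concentration
constant for $\eta$. Choose an open $\cO$ such that $\Gamma^{(n)}(y:\cO)$ is covered by at
most $e^{cn^2/2}$ balls of radius $\varepsilon$ for large $k$.

Apply Kaplansky's theorem to the universal $C^*$-algebra of an $R$-bounded tuple. It gives
$*$-polynomials $g'$ that obey the norm bounds for $y$ on all $R$-bounded tuples, with
$\ell_{g'(x),x}\in\cO$ and $\|g'(x)-g(x)\|_2<\varepsilon$. With probability tending to $1$,
$g'(X)$ lies in $\Gamma^{(n)}(y:\cO)$ and is within $\varepsilon$ of $g(X)$. By the
pigeonhole principle, for large $k$ there is a tuple $C$ such that
\[E=\{A\text{ $R$-bounded}:\dorb(g(A),C)<2\varepsilon\}\]
has probability greater than $e^{-cn^2}$. The $\eta$-neighborhood of the complement of
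$N_\eta(E)$ misses $E$, so that complement has probability less than $1/2$. Applying
concentration to $N_\eta(E)$ gives $\P(X\in N_{2\eta}(E))\to1$. So with probability tending
to $1$, both $g(X)$ and $g(Y)$ are within $3\varepsilon$ of $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:general}]
(i) Let $\varepsilon>0$. Approximate $f$ by finite sums as in the definition, and freeze the
coefficients at $\ell_x$. This gives $*$-polynomials $g$ with
$\|f(z)-g(z)\|_2<\varepsilon$ for all $R$-bounded $z$ whose law is near $\ell_x$. By Lemma
\ref{L:collapse}, $\P(\dorb(f(X),f(Y))<8\varepsilon)\to1$. So $\dorb(f(X),f(Y))\to0$ and
$\ell_Y\to\ell_x$ in probability. By Fubini's theorem we may take $A^{(k)}$ to be a suitable
$R$-bounded value of $Y^{(k)}$.

(ii) Suppose that $Q$ is nonamenable and $h(Q:M)\leq0$. Take $p$ and $u=(u_1,\dots,u_m)$ from
Theorem \ref{T:Haagerup}, with $\delta=\tau(p)/2$. The algebra $M$ is a direct summand of
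$C^*(x)^{**}$. So local reflexivity gives complete contractions
$\phi\colon\operatorname{span}\{u_j\}\to C^*(x)$ that converge weakly to the inclusion into
$M$. After taking convex combinations, they converge in $\|\cdot\|_2$. Each
$\phi\otimes\overline\phi$ is contractive for the minimal tensor norm. Approximating the
$\phi(u_j)$ in operator norm, we obtain for each $\varepsilon>0$ a tuple $g$ of
$*$-polynomials with
\[\|g(x)-u\|_2<\varepsilon,\qquad
\Big\|\sum_jg_j(x)\otimes\overline{g_j(x)}\Big\|_\infty<\frac{m\tau(p)}2.\]
For a unitary $W$, the number $\sum_j\tr(g_j(X)Wg_j(Y)^*W^*)$ is a matrix coefficient of
$\sum_jg_j(X)\otimes\overline{g_j(Y)}$ at a unit vector. Expanding the square therefore gives
\[\dorb(g(X),g(Y))^2\geq\|g(X)\|_2^2+\|g(Y)\|_2^2
-2\Big\|\sum_jg_j(X)\otimes\overline{g_j(Y)}\Big\|_\infty.\]
By strong convergence, the right side converges in probability. For small $\varepsilon$ its
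limit is at least $2(\sqrt{m\tau(p)}-\varepsilon)^2-m\tau(p)>36\varepsilon^2$. This
contradicts Lemma \ref{L:collapse}. The last assertion follows from P1 and P2, exactly as in
Theorem \ref{T:main} (i).
\end{proof}

\section{Closing remarks}\label{S:close}

The proof of Theorem \ref{T:main} depends on the order of the choices in Step 1. The element
$u_0$ is chosen after $t$, so we have no control over $L$, and $c$ may be very small. The
spectral gap makes this harmless. It gives condition (d) for every $n$ with the same
$u_1,\dots,u_m$ and the same $\delta$. Hence $n$ can be chosen last, and the exponent in
Lemma \ref{L:count} can be pushed below $c$.

The argument bounds the number of large singular values of $T_A$ but never excludes them. It
therefore gives no proof of \eqref{E:strong} itself, nor of the conjectures in \cite{HJK26}.
It does show that consequences drawn from Theorem \ref{T:main} (ii) and the general
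properties of $h$, such as the coarseness of maximal amenable subalgebras of $L(\F_r)$
\cite{HJK25}, do not require strong convergence.

\end{document}
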